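# The collision of three impulsive gravitational waves without symmetry or smallness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the Einstein vacuum equations locally through the transversal collision of three impulsive gravitational waves. The background, fronts, amplitudes and polarizations are arbitrary, and no symmetry is assumed. The solution is Lipschitz, and it is unique in wave coordinates within a piecewise $H^2$ class. It is piecewise smooth outside the light cone of the collision curve, and $C^{1,a}\cap H^2$ up to the fronts for $a<1/4$. We also show that a collision of three nontrivial waves always destroys the smoothness of an outgoing front. Previously, three-wave collisions had been constructed only for small amplitudes in polarized $U(1)$ symmetry, and without uniqueness.

## 1. Introduction

### Known results

An impulsive gravitational wave is a Lipschitz vacuum metric whose curvature has a delta singularity on a null hypersurface [P]. Such metrics lie below the reach of the bounded $L^2$ curvature theorem [KRS].

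Khan and Penrose [KP] found an explicit collision of two waves. Luk and Rodnianski [LR1, LR2] treated one and two waves without symmetry, and showed that the metric stays smooth away from the fronts. Their method uses a double null foliation and does not extend to three waves.

The best result for three waves is due to Luk and Van de Moortel [LV1, LV2]. They assume **polarized $U(1)$ symmetry and small amplitude**. They construct a Lipschitz solution that is $H^2_{\rm loc}\cap C^{1,a}_{\rm loc}$, $a<1/4$, away from the fronts. Their proof uses compactness and gives no uniqueness. They note that their method handles more waves in the same symmetry class.

For semilinear equations, triple interactions were analysed in [RR, B, MR].

### Results

Let $g_0$ be a smooth vacuum metric near a point $p$ of a 4-manifold. An *impulsive wave on $g_0$* consists of a smooth null hypersurface $N\ni p$ and a smooth metric $g_N$ with $g_N=g_0$ at the points of $N$. We require the metric equal to $g_0$ before $N$ and to $g_N$ after $N$ to be vacuum in distributions.

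On $N$ we have $\partial_\lambda(g_N-g_0)=\nu_\lambda b$, where $\nu$ is a conormal. The wave is *nontrivial at $p$* if $b|_{T_pN}\ne0$, that is, if the delta part of its curvature is nonzero at $p$.

**Theorem 1.** Let $(N_i,g_i)$, $1\le i\le n$, $n\ge3$, be impulsive waves on $g_0$. Suppose the fronts are pairwise transversal and contain a common curve $\Gamma\ni p$. For $n=3$ the last condition is automatic. Fix $a\in(1/6,1/4)$. Near $p$ there is a Lipschitz metric $g$, in wave coordinates, with $\mathrm{Ric}(g)=0$ in distributions and with the following properties.

(a) The $N_i$ continue as piecewise smooth null hypersurfaces, which cut the neighbourhood into $n(n-1)+2$ cells. Before all the waves, $g=g_0$. In the cell where only wave $i$ has been crossed, $g$ is isometric to $g_i$.

(b) The metric is smooth up to the boundary in every cell except the cell $\mathcal C$ that lies after all the waves.

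(c) We have $g\in C^{1,a}(\overline{\mathcal C})\cap H^2(\mathcal C)$. In $\mathcal C$, the metric is smooth outside the future light cone of $\Gamma$ and $H^3_{\rm loc}$ inside it.

(d) Let $g'$ be a Lipschitz vacuum metric in wave gauge that agrees with $g$ in the $n+1$ incoming cells described in (a) and is $H^2$ in each other cell. Then $g'=g$ near $p$.

No compatibility between the waves is required. For example, one may take three of Penrose's waves
$$-2\,du\,dv+|(I+u_+\nabla^2h)\,dx|^2,\qquad x\in\mathbb R^2,$$
on Minkowski space, with any three distinct directions and any harmonic profiles $h(x)$.

The exception in (b) cannot be removed.

**Theorem 2.** Let $n=3$, and let all three waves be nontrivial at $p$. Then at least one of the three fronts bounding $\mathcal C$ is $C^{2,1}$ but not $C^3$. Its null expansion is not $C^1$ across the generators issuing from $\Gamma$. Consequently $g\notin C^3(\overline{\mathcal C})$.

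These results are local near the collision and assume piecewise smooth incoming waves. Within their symmetry class, [LV1, LV2] also treat data of finite regularity and smoothed waves, which we do not. Nor do we treat four waves with linearly independent conormals.

### Method

We follow Williams [W] in using conormal estimates, and our construction resembles the scheme he used for semilinear pulses of width $\epsilon$. He first solves away the terms involving fewer waves. The remaining error lives in a small interaction region, and its corrector is cut off at scale $\sqrt\epsilon$. The remainder is then controlled in $L^\infty$ through conormal estimates going back to Métivier [M].

Here the normalized distance $\rho$ to the light cone of $\Gamma$ plays the role of $\epsilon$. Repeated two-wave collisions give $n$ smooth solutions in the future of $\Gamma$. We show that neighbouring ones agree to high order along certain rays, and we patch them at angular scale $\sqrt\rho$. The error has size $\sqrt\rho$ and lives in cusps of width $\sqrt\rho$. This is just small enough for a quasilinear conormal estimate that gives a Lipschitz bound.

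That estimate uses Klainerman's vector fields [K], with weighted energies and a null decomposition in the manner of [A, LiR].

## 2. A general system and two-wave collisions

Consider a system in $3+1$ dimensions,
$$G^{\alpha\beta}(x,\phi)\,\partial_\alpha\partial_\beta\phi=Q(x,\phi,\partial\phi).\tag{1}$$
Here $\phi$ is vector valued, $G$ and $Q$ are smooth, and $G$ is Lorentzian. For Lipschitz $\phi$ we read the left side as $\partial_\alpha(G^{\alpha\beta}\partial_\beta\phi)-(\partial_\alpha G^{\alpha\beta})\partial_\beta\phi$. "Null for $\phi$" means null for $G(x,\phi(x))$. Neighbourhoods of $p$ are shrunk without comment.

**Theorem 3.** Let $\phi_\emptyset$ be a smooth solution of (1). Let $N_1,\dots,N_n$ be null for $\phi_\emptyset$ and arranged as in Theorem 1. Let $\phi_i$ be smooth, equal to $\phi_\emptyset$ on $N_i$, and a solution to the future of $N_i$. Then (1) has a Lipschitz solution near $p$ that equals $\phi_\emptyset,\phi_1,\dots,\phi_n$ in the incoming cells. It has the cell structure, regularity and uniqueness stated in (a)–(d).

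Besides the classical Cauchy theory, we use one published existence theorem.

**Rendall's theorem [R].** Prescribe smooth values of $\phi$ on two transversal hypersurfaces, agreeing on the intersection, such that both hypersurfaces are null for these values. Near the intersection, (1) has a unique solution with these values in the future wedge. It is smooth up to the boundary.

The curve $\Gamma$ is spacelike. Choose coordinates $x=(t,y,z)$, $y\in\mathbb R^2$, with $p=0$ and $\Gamma=\{t=y=0\}$, such that $G(x,\phi_\emptyset)$ is the Minkowski form $\mathbf m$ on $\Gamma$. We write null hypersurfaces as graphs $t=F(y,z)$, with conormal $\nu=dt-dF$.

For $N_i$ we have $F_i=\omega_i(z)\cdot y+O(|y|^2)$, with distinct unit vectors $\omega_i$ of angle $\vartheta_i(z)$. Label the waves periodically by $i\in\mathbb Z$, so that $\vartheta_i<\vartheta_{i+1}$ and $\vartheta_{i+n}=\vartheta_i+2\pi$.

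**Lemma 2.1.** Let $\phi,\phi',\phi''$ be smooth. Let the graphs of $F',F''$ be null for $\phi$ and meet transversally in $\Delta\ni0$. Suppose $\phi'=\phi$ on the first graph and $\phi''=\phi$ on the second.

Let $\tilde F'$ define the hypersurface that is null for $\phi''$ and tangent to the graph of $F'$ along $\Delta$. Define $\tilde F''$ symmetrically. Then there is a smooth $\phi'''$ near $0$ that solves (1) in $t\ge\max(\tilde F',\tilde F'')$, equals $\phi''$ on the graph of $\tilde F'$, and equals $\phi'$ on the graph of $\tilde F''$.

On $\Delta$, writing $d(\phi''-\phi)=b''\nu''$, we have
$$d\phi'''=d\phi'+d\phi''-d\phi,\qquad \mathrm{Hess}(\tilde F'-F')=\frac{\partial_\phi G(\nu',\nu')\,b''}{2G(\nu',\nu'')}\,(\nu''-\nu')^{\otimes2}.\tag{2}$$

*Proof.* The metrics agree on the spacelike surface $\Delta$, so null geodesics from $\Delta$ generate the new hypersurfaces. Rendall's theorem gives $\phi'''$ in the wedge. There it differs from a smooth function having the required values on the two full graphs by a smooth multiple of $(t-\tilde F')(t-\tilde F'')$. Extend that multiple smoothly.

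On $\Delta$, the differential of $\phi'''-\phi''-\phi'+\phi$ vanishes on both tangent hyperplanes. This gives the first identity.

The function $\tilde F'-F'$ vanishes to second order on $\{F'=F''\}$, so its Hessian there is $c(\nu''-\nu')^{\otimes2}$. Differentiating the two eikonal equations and subtracting gives $2c\,G(\nu',\nu'')=\partial_\phi G(\nu',\nu')b''$. ∎

Let $I=[i,j]$ be an interval of integers with $1\le|I|\le n$, taken modulo translation by $n$. We define a smooth $\phi_I$ and, for each endpoint $e$ of $I$, a null graph $N_{I,e}=\{t=F_{I,e}\}$ on which $\phi_I=\phi_{I\setminus e}$.

For $|I|=1$ these are the data. For $|I|\ge2$ apply Lemma 2.1 with
$$\phi=\phi_{I\setminus\{i,j\}},\quad\phi'=\phi_{I\setminus j},\quad\phi''=\phi_{I\setminus i},\quad F'=F_{I\setminus j,i},\quad F''=F_{I\setminus i,j}.$$
Set $\phi_I=\phi'''$, $F_{I,i}=\tilde F'$, $F_{I,j}=\tilde F''$ and $\Delta_I=\Delta$. Thus $\phi_I$ solves (1) in the wedge $W_I=\{t\ge\max(F_{I,i},F_{I,j})\}$.

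All these surfaces contain $\Gamma$. Induction using (2) gives, on $\Gamma$,
$$d\phi_I=d\phi_\emptyset+\sum_{l\in I}b_l\nu_l,\qquad dF_{I,e}=dF_e,\qquad\mathrm{Hess}\,F_{I,e}=\mathrm{Hess}\,F_e+\sum_{l\in I\setminus e}M_{el}.\tag{3}$$
Here $d(\phi_l-\phi_\emptyset)=b_l\nu_l$, and $M_{el}$ depends only on waves $e$ and $l$.

## 3. Matching, and the light cone

Put $\psi_k=\phi_{[k,k+n-1]}$. By (3), all the $\psi_k$ have the same 1-jet on $\Gamma$.

Fix $k$, and put
$$\phi_*=\phi_{[k+1,k+n-1]},\qquad v=t-F_{[k,k+n-1],k},\qquad v'=t-F_{[k+1,k+n],k+n}.$$
The hypersurfaces $v=0$ and $v'=0$ are two continuations of front $k$, which cross the other waves in opposite orders. Both are null for $\phi_*$. Moreover
$$\psi_k=\phi_*+vb,\qquad\psi_{k+1}=\phi_*+v'b'$$
with $b,b'$ smooth.

The generators of $\{v=0\}$ through $\Gamma$ sweep out a surface $\{v=\eta=0\}$, where $\eta(y,z)=\omega_k^\perp\cdot y+O(|y|^2)$ and $\omega^\perp$ is $\omega$ rotated by $\pi/2$. Let $B_k$ be the part of this surface with $t\ge0$.

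**Lemma 3.1.** The function $v-v'$ is a smooth multiple of $\eta^3$. For $t\ge0$ there are smooth $A_1,A_2,A_3$ with
$$\psi_{k+1}-\psi_k=v^2A_1+v\eta A_2+\eta^3A_3.\tag{4}$$

*Proof.* Subtracting the two eikonal equations gives a homogeneous linear first-order equation for $v-v'$, with smooth coefficients. By (3), the 2-jet of $v-v'$ vanishes on $\Gamma$. It therefore vanishes along the characteristics from $\Gamma$, which are the common generators. This proves the first claim.

On $B_k$ the functions $\phi_*,\psi_k,\psi_{k+1}$ all solve (1), since $\omega_e\cdot\omega_k<1$ for $e\not\equiv k$. Subtracting the equations for $\psi_k$ and $\phi_*$ gives
$$2G(dv,db)+(G^{\alpha\beta}\partial_\alpha\partial_\beta v)\,b=Q(x,\phi_*,d\phi_*+b\,dv)-Q(x,\phi_*,d\phi_*).$$
This is an ODE along the generators of $B_k$, and it involves only the 2-jet of $v$. So $b'$ solves the same ODE. By (3), $b=b'$ on $\Gamma$, and hence on $B_k$. Now apply Taylor's formula to
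$$\psi_{k+1}-\psi_k=v(b'-b)+(v'-v)b'.\qquad∎$$

Let $\theta$ be the polar angle of $y$. The future null geodesics of $G(x,\psi_k)$ normal to $\Gamma$ form a null cone
$$|y|=R_k=t+t^2\gamma_k(t,\theta,z),$$
with $\gamma_k$ smooth up to $t=0$. The cones for $\psi_k$ and $\psi_{k+1}$ both contain $B_k$ and are tangent there to $\{v=0\}$. On $B_k$ we have $\theta=\theta_k(t,z)$, with $\theta_k$ smooth and $\theta_k(0,z)=\vartheta_k(z)$. Put $\sigma_k=\theta-\theta_k$.

**Lemma 3.2.** We have $\gamma_{k+1}-\gamma_k=O(|\sigma_k|^3)$.

*Proof.* With $\omega=y/|y|$, the eikonal equation for $|y|=R$ says that
$$\omega\cdot dy-R_t\,dt-(R_\theta/R)\,\omega^\perp\!\cdot dy-R_z\,dz$$
is null. At $t=0$, the derivative of this equation with respect to $R_t$ is $-2$, and its derivative with respect to the entry $R_\theta/R$ is $0$. Also $R_\theta=O(t^2)$.

Hence the factors $1/R$ cause no singularity when we subtract the equations. The difference $\delta=R_{k+1}-R_k$ satisfies
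$$\delta_t+c_1\delta_\theta+c_2\delta_z+c_3\delta=c_4\,(\psi_{k+1}-\psi_k)\big|_{|y|=R_k},\qquad\delta|_{t=0}=0,$$
with coefficients smooth up to $t=0$.

On the cone, $v=O(\sigma_k^2)$ and $\eta=O(\sigma_k)$. By (4) the right side is $O(|\sigma_k|^3)$. The vector field on the left is tangent to $\{\sigma_k=0\}$, where it is the common generator. So $|\sigma_k|$ stays comparable to its initial value along characteristics, and $\delta=O(|\sigma_k|^3)$. The smooth function $\delta/t^2$ therefore vanishes to third order on $\sigma_k=0$. ∎

### Flattening the cone

Put $\gamma=\gamma_k$ for $\theta_{k-1}\le\theta\le\theta_k$. By Lemma 3.2, $\gamma\in W^{3,\infty}$. Let
$$\mathcal J=\{t\ge0,\ |y|\le t+t^2\gamma\}.$$

Let $Y$ range over the closed unit disc and set $\rho=1-|Y|^2$. Call a function of $(t,Y,z)$ *regular* if it is $W^{3,\infty}$, smooth where $\rho>0$, and has fourth derivatives $O(1/\rho)$. Smooth functions of regular functions are regular.

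Extend $\gamma$ from $|Y|=1$ to a regular function: extend it across $t=0$, mollify in $(t,\theta,z)$ at scale $\rho$, and cut off near $Y=0$. For small $t$, the formula
$$y=(1+t\gamma)\,\xi,\qquad\xi=tY,$$
identifies $\mathcal J$ with the round cone $|\xi|\le t$. We call $X=(t,\xi,z)$ the *flat coordinates*. The change of variables and its inverse are $C^{1,1}$, and they are smooth in the interior.

The functions $U=v/t$ and $Z=\eta/t$ are regular. At $t=0$ they equal $1-\omega_k\cdot Y$ and $\omega_k^\perp\cdot Y$. By tangency along $B_k$, when $t,\rho,\sigma_k$ are small,
$$U=(\tfrac12+o(1))(\rho+\sigma_k^2),\qquad Z=(1+o(1))\,\sigma_k+O(\rho).\tag{5}$$
Elsewhere $U>0$. The same holds for $v'/t$. Consequently **every $\psi_k$ solves (1) throughout $\mathcal J$**.

### The cells

Let $I=[i,j]$ with $2\le|I|\le n$. The function $(F_{I,i}-F_{I,j})/|y|$ is smooth in $(|y|,\theta,z)$. At $|y|=0$ it has a simple zero at $\theta=\frac12(\vartheta_i+\vartheta_j)+\pi$. This zero continues to a surface $\theta=\vartheta_I(|y|,z)$, which is the projection of one half $\Delta_I^+$ of $\Delta_I$.

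For $I=[k,k+n]$, let $\theta=\vartheta_I$ be the projection of $B_k$. The same formula holds for it at $|y|=0$.

For $1\le\ell=|I|\le n$, define
$$\Sigma_I=\{\vartheta_{[i-1,j]}\le\theta\le\vartheta_{[i,j+1]}\},\qquad f_\ell=\max(F_{I,i},F_{I,j})\ \text{ on }\Sigma_I.$$
For each $\ell$ these $n$ sectors cover all angles. Adjacent pieces meet along some $\Delta^+_{I'}$ or $B_k$, so $f_\ell$ is Lipschitz. Let $t=f_{n+1}$ be the boundary of $\mathcal J$.

At $|y|=0$, $f_\ell/|y|$ is the $\ell$-th smallest of the numbers $\cos(\theta-\vartheta_e)$. So for $\ell<n$, the function $(f_{\ell+1}-f_\ell)/|y|$ is positive at $|y|=0$, apart from simple one-sided zeros on the boundaries of the sectors $\Sigma_I$. It vanishes identically on these boundaries. Hence $f_\ell\le f_{\ell+1}$ near $0$, with equality only on the sector boundaries. For $\ell=n$ the same conclusion follows from (5).

Set
$$C_\emptyset=\{t<f_1\},\qquad C_I=\{(y,z)\in\Sigma_I,\ f_\ell<t<f_{\ell+1}\},\qquad\mathcal C=\{t>f_n\},$$
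and put $\phi=\phi_I$ on $C_I$. Each face of the graphs of $f_1,\dots,f_n$ lies in some $N_{I,e}$ and separates $C_{I\setminus e}$ from $C_I$. Thus $\phi$ is continuous outside $\mathcal J$.

The last cell $\mathcal C$ consists of the cone and the $n$ regions $C_I$ with $|I|=n$. It remains to fill in the cone.

## 4. The approximate solution in the cone

We work in flat coordinates, with $u=t-|\xi|\approx t\rho$. Let $\partial$ denote any coordinate derivative, and let $T$ denote any of the fields
$$S=t\partial_t+\xi\cdot\partial_\xi,\qquad\Omega=\xi_1\partial_{\xi_2}-\xi_2\partial_{\xi_1},\qquad K_i=t\partial_{\xi_i}+\xi_i\partial_t,\qquad\partial_z.$$
Each $T\rho/\rho$ is a smooth function of $Y$, and $[T,\partial]$ is a constant combination of the $\partial$'s. Define, summing over all choices of fields,
$$|f|_m=\sum_{j+l\le m}\rho^{\,j+l/2}\,t^j\,|\partial^jT^lf|,\qquad\|f\|_{m,s}=\big\|\rho^{-s}|f|_m\big\|_{L^2(dY\,dz)}.$$
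The norm is taken at fixed $t$. The quantities $|f|_m$ obey the product and chain rules, and $|\rho^sf|_m\approx\rho^s|f|_m$. For regular $f$,
$$|f|_4\lesssim|f|+\rho^{1/2}|Tf|+\rho.\tag{6}$$

The *interaction region* is
$$\mathcal K=\{|\sigma_k|\le C\sqrt\rho\ \text{ for some }k\}\cup\{\rho\ge\tfrac12\},$$
with $C$ large. We have $\int_{\mathcal K}\rho^{-q}\,dY<\infty$ for $q<3/2$.

**Lemma 4.1.** There is a function $\Phi$, smooth in the open cone, with the following properties.

1. Off $\mathcal K$, $\Phi=\psi_k$ for $\theta_{k-1}<\theta<\theta_k$.
2. On $\mathcal K$, $|\Phi-\psi_k|_4\lesssim t^2\rho^{3/2}$. Here $k$ is the index of the cusp when $\rho$ is small, and is arbitrary otherwise.
3. The error $E$ of $\Phi$ in (1), left side minus right side, vanishes off $\mathcal K$ and satisfies $|E|_2\lesssim\rho^{1/2}$. Hence $\|E\|_{2,1+a}\lesssim1$ for $a<1/4$.

*Proof.* Let $\chi$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. For $y/t$ near $\omega_k(0)$ use
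$$\psi_k+\varepsilon,\qquad\varepsilon=\chi(Z/\sqrt U)\,(\psi_{k+1}-\psi_k).$$
Near the rest of the arc from $\omega_{k-1}$ to $\omega_k$ use $\psi_k$. In the interior use $\psi_1$. Patch these with a smooth partition of unity in $y/t$. By (5), property 1 holds when $C$ is large.

All differences $\psi_i-\psi_j$ vanish to second order on $\Gamma$. So away from the points $\omega_k$, the functions $(\Phi-\psi_1)/t^2$ and $E$ are smooth in $(t,y/t,z)$. It remains to treat the cusps, where $U\approx\rho$ and $|Z|\lesssim\sqrt U$.

There we use the smooth coordinates $(v,\eta,t,z)$. Write $f\in\mathcal S^q_s$ if, as a function of $(t,z,U,Z)$,
$$|(t\partial_t)^{i}\partial_z^{i'}\partial_U^j\partial_Z^lf|\lesssim t^q\,U^{s-j-l/2}\qquad\text{for all }i,i',j,l.$$
By (4), $\varepsilon\in\mathcal S^2_{3/2}$. Each of $\partial_v,\partial_\eta,\partial_t,\partial_z$ lowers $q$ by at most $1$. They lower $s$ by $1,\frac12,0,0$ respectively.

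Consider the metric $G(x,\psi_k)$. Since $\{v=0\}$ is null, $G^{vv}$ is a smooth multiple of $v$. Since the generators are tangent to $B_k$, $G^{v\eta}$ is a smooth combination of $v$ and $\eta$. Therefore
$$G^{\alpha\beta}(x,\psi_k)\,\partial_\alpha\partial_\beta\varepsilon\in\mathcal S^0_{1/2}.$$
Because $\psi_k$ is a solution, the other terms of $E$ are $\varepsilon\,\partial^2\Phi$, $\varepsilon$ and $\partial\varepsilon$, with coefficients in $\mathcal S^0_0$. These also lie in $\mathcal S^0_{1/2}$.

Finally, $|TU|\lesssim\rho+|\sigma_k|$. So (6) gives $|U|_4\lesssim\rho$ and $|Z|_4\lesssim\rho^{1/2}$ in the cusp. By the chain rule, $f\in\mathcal S^q_s$ implies $|f|_4\lesssim t^q\rho^s$. This proves properties 2 and 3. ∎

We seek $\phi=\Phi+r$. In flat coordinates, (1) becomes
$$Pr:=\big(\mathbf m+h+\mathcal G(A,r)\big)^{\alpha\beta}\partial_\alpha\partial_\beta r=\mathcal N(A,r/\rho,\partial r)-E.\tag{7}$$
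Here $\mathbf m+h$ is $G(x,\Phi)$ in flat coordinates, and
$$A=(x,\ \partial x,\ \partial^2x,\ \Phi,\ \partial\Phi,\ \rho\,\partial^2\Phi,\ \rho).$$
The functions $\mathcal G,\mathcal N$ are smooth, with $\mathcal G(A,0)=0$ and $\mathcal N(A,0,0)=0$. The argument $r/\rho$ comes from writing $r\,\partial^2\Phi=(r/\rho)(\rho\,\partial^2\Phi)$.

The coefficients have three properties.

* **(H1)** $t^j|\partial^jT^lh|\lesssim t$ for $j+l\le2$, $j\le1$, and $t^2|\partial^2h|\lesssim t/\rho$.
* **(H2)** $h(du,du)=0$ at $\rho=0$.
* **(H3)** $|A|_2\lesssim1$ and $\|E\|_{2,1+a}\lesssim1$.

To see (H1), note that with $\psi_k$ in place of $\Phi$, the function $h/t$ is $W^{2,\infty}$ in $(t,Y,z)$. Lemma 4.1(2) controls the difference. Property (H2) says that $\partial\mathcal J$ is null. Property (H3) follows from Lemma 4.1 and the regularity of $\gamma$: the second derivatives of $\partial^2x$ in $(t,Y,z)$ are $O(1/\rho)$, and they enter $|A|_2$ with a factor of at most $\rho$.

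In $h,A,E$ replace $z$ by a small smooth periodic function equal to $z$ near $0$. This preserves (H1)–(H3), so we may take $z\in\mathbb R/\mathbb Z$.

## 5. The conormal estimate

**Proposition 5.1.** Assume (H1)–(H3). For small $t_0$, equation (7) has a solution $r\in H^3_{\rm loc}$ in $\{|\xi|<t\le t_0\}$ with
$$\|\partial r\|_{2,1+a}+t^{-1}\|r\|_{2,2+a}\lesssim t^{1/2}.$$
Its extension by zero is $C^{1,a}\cap H^2$.

We use the energy current
$$J^\alpha[w]=\tfrac12\delta^\alpha_0\,G(dw,dw)-G^{\alpha\beta}\partial_\beta w\cdot\partial_tw.$$
For any function $u$ with $\partial_tu=1$, put $\bar\partial w=dw-\partial_tw\,du$. Direct computation gives
$$\partial_\alpha J^\alpha=-G^{\alpha\beta}\partial_\alpha\partial_\beta w\cdot\partial_tw+O(|\partial G||\partial w|^2),\qquad J\cdot du=\tfrac12G(\bar\partial w,\bar\partial w)-\tfrac12G(du,du)|\partial_tw|^2.\tag{8}$$
The form $\bar\partial w$ has no $dt$ component. So for $G$ near $\mathbf m$ we have $G(\bar\partial w,\bar\partial w)\approx|\bar\partial w|^2$ and $J^0\approx|\partial w|^2$.

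*Proof.* **Step 1: elementary inequalities.** For $u=t-|\xi|$ we have
$$t\bar\partial_i=K_i+\frac{\xi_i}{|\xi|}\,\frac{tS-\xi\cdot K}{t+|\xi|}\quad(i=1,2),\qquad\bar\partial_z=\partial_z,\qquad|Tu|\le u.$$
It follows that, for any tensor $k$,
$$t|\bar\partial w|\lesssim|Tw|\lesssim|\bar\partial w|+u|\partial w|,\qquad|k^{\alpha\beta}\partial_\alpha\partial_\beta w|\lesssim|k(du,du)||\partial^2w|+|k||\bar\partial\partial w|.\tag{9}$$

Both $h(du,du)$ and its $T$-derivatives vanish at $\rho=0$. By (H1) they are $O(t\rho)$. Also $d(Tu)$ is a bounded multiple of $du$ plus $O(\rho)$ near the cone. Therefore
$$|h(du,du)|+|(\mathcal L_Th)(du,du)|\lesssim t\rho.\tag{10}$$

Cover the region $\rho\approx\delta$ by boxes of radial size $\delta$ and of size $\sqrt\delta$ in $\theta$ and $z$. Each box has volume about $\delta^2$. Rescale the boxes to unit size and apply the Sobolev inequalities in three dimensions. This gives
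$$\|\rho^{1-s}f\|_\infty\lesssim\|f\|_{2,s},\qquad\|\rho^{2/3-s}f\|_6\lesssim\|f\|_{1,s},\qquad\|\rho^{1-s-s'}ff'\|_2\lesssim\|f\|_{1,s}\|f'\|_{1,s'}.\tag{11}$$

Suppose $r$ vanishes near $\rho=0$. Hardy's inequality $\|\rho^{-s}f\|_2\lesssim\|\rho^{1-s}\partial_Yf\|_2$, valid for $s>1/2$, applies to $T^lr$ for $l\le2$. It yields
$$\|r\|_{2,2+a}\lesssim t\|\partial r\|_{2,1+a},\qquad\|r\|_{3,2+a}\lesssim t\|\partial r\|_{2,1+a}+\|\rho^{-1/2-a}T^3r\|_2.\tag{12}$$

**Step 2: approximation and bootstrap.** Multiply $E$ by a cutoff function of $t\rho/\epsilon$ that vanishes for $t\rho\le\epsilon$ and equals $1$ for $t\rho\ge2\epsilon$. Then (H3) holds uniformly in $\epsilon$.

By (10), $d(ue^{Ct})$ is timelike for large $C$. So the causal future of the source lies in $\{ue^{Ct}\ge\epsilon/2\}$, which stays away from the boundary of the cone. Cut off $h,\mathcal G,\mathcal N$ outside a neighbourhood of this set.

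The classical theory now gives a smooth solution $r$ with zero initial data, supported in that set. It continues as long as $r$ stays small and $(r,\partial_tr)$ stays bounded in $H^3\times H^2$.

Put
$$\mathcal E=t^{-1/2}\|\partial r\|_{2,1+a},\qquad\mathcal F=t^{-1/2}\|r\|_{3,2+a},\qquad\mathcal M=\sup\mathcal E^2+\int(\mathcal E^2+\mathcal F^2)\,\frac{dt}t.$$
The supremum and integral are over an interval of existence $(0,t_1]$ with $t_1\le t_0$. We claim that
$$\mathcal M\le1\quad\text{implies}\quad\mathcal M\le Ct_0,$$
with $C$ independent of $\epsilon$ and $t_1$. For small $t_0$, continuity then gives a solution on $(0,t_0]$ with $\mathcal M\le1$.

Assume $\mathcal M\le1$. By (11) and (12),
$$|\partial r|\lesssim t^{1/2}\rho^a,\qquad|r|\lesssim t^{3/2}\rho^{1+a},\qquad|r|_1\lesssim t^{1/2}\rho^{1+a}\mathcal F.\tag{13}$$
Put $h_1=\mathcal G(A,r)$ and $G=\mathbf m+h+h_1$. Then $|h_1|_m\lesssim|r|_m$ for $m\le2$, and
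$$|G-\mathbf m|\lesssim t,\qquad|\partial G|\lesssim1,\qquad|G(du,du)|\lesssim u.$$

**Step 3: a triangular system of energy estimates.** Let $V=\partial^jT^l$ with $j+l\le2$. Its *weight* is $\mathsf w=j+l/2$. Put $q=\mathsf w-1-a$. Summing over all such $V$ with given $j,l$, define
$$e_{jl}=t^{j-1/2}\|\rho^q\partial Vr\|_2,\qquad\beta_{jl}=t^{j-1/2}\|\rho^{q-1/2}\bar\partial Vr\|_2,\qquad s_{jl}=t^{j+1/2}\|\rho^qPVr\|_2.$$
Then $\mathcal E\approx\sum e_{jl}$. By (9) and (12), $\mathcal F\lesssim\mathcal E+\beta_{02}$.

Integrate $\partial_\alpha(\lambda J^\alpha[Vr])$ with
$$\lambda=t^{-\kappa}u^{2q},\qquad\kappa=1+l-2a>0.$$
Since $d\xi=t^2dY$, we have $\int\lambda J^0\,d\xi\,dz\approx e_{jl}^2$. Also
$$J\cdot d\lambda=-\frac\kappa t\,\lambda J^0+\frac{2q}u\,\lambda\,J\cdot du.$$
The terms of (8) containing $\partial G$ or $G(du,du)$ contribute $O(\lambda|\partial Vr|^2)$. For small $t_0$ they are absorbed by the term with $\kappa/t$. Cauchy–Schwarz then gives
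$$\sup e_{jl}^2+\int\big(e_{jl}^2+\mathbf 1_{q<0}\,\beta_{jl}^2\big)\frac{dt}t\lesssim\int\big(s_{jl}^2+\mathbf 1_{q>0}\,\beta_{jl}^2\big)\frac{dt}t.$$

We have $q<0$ except when $(j,l)=(1,1)$ or $(2,0)$. In those two cases (9) gives
$$\beta_{11}\lesssim e_{02}+e_{01},\qquad\beta_{20}\lesssim e_{11}+e_{10}.$$
Use the estimates with $q<0$ first, then $(1,1)$, then $(2,0)$. The result is
$$\mathcal M\lesssim\sum_{j+l\le2}\int s_{jl}^2\,\frac{dt}t.\tag{14}$$

**Step 4: the sources.** All our fields are affine. They preserve $\mathbf m$, except that $\mathcal L_S\mathbf m=-2\mathbf m$. So $PVr$ is a linear combination of terms
$$V'(Pr)\qquad\text{and}\qquad\big(\mathcal L_{V_1}(h+h_1)\big)^{\alpha\beta}\partial_\alpha\partial_\beta V_2r.$$
Here $V'$ is $V$ with some $T$'s possibly omitted. The words $V_i=\partial^{j_i}T^{l_i}$ satisfy $j_1+j_2=j$ and $\mathsf w_1+\mathsf w_2\le\mathsf w$. The word $V_2$ is shorter than $V$, so $\mathsf w_2\le\mathsf w-\frac12$. In particular
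$$t^{j_2+1/2}\|\rho^{\mathsf w_2-a}\partial^2V_2r\|_2\lesssim\mathcal E.\tag{15}$$
We bound the contribution of each type of term to $s_{jl}$.

*The terms $V'(Pr)$.* Put $\zeta=(r/\rho,\partial r)$. Then $\zeta$ is bounded, $\|\zeta\|_{2,1+a}\lesssim t^{1/2}$, and $|\mathcal N|_2\lesssim|\zeta|_2+|\zeta|_1^2$. By (11),
$$\|\mathcal N(A,\zeta)\|_{2,1+a}\lesssim t^{1/2}.\tag{16}$$
With (H3), the contribution is $O(t^{1/2})$.

*The terms with $h$ and $\mathsf w_1\ge1$.* By (H1), $t^{j_1}|\mathcal L_{V_1}h|\lesssim t\rho^{1-\mathsf w_1}$. By (15) the contribution is $O(t\mathcal E)$.

*The terms with $h$ and $\mathsf w_1\le\frac12$.* By (9) and (10), such a term is bounded by $t\rho|\partial^2V_2r|+|T\partial V_2r|$. Since $q\ge\mathsf w_2-\frac12-a$, the contribution is again $O(t\mathcal E)$.

*The terms with $h_1$ and $V_1$ of length at most one.* By (13), $t^{j_1}|\mathcal L_{V_1}h_1|\lesssim t^{1/2}\rho^{1-\mathsf w_1}\mathcal F$. By (15) the contribution is $O(t^{1/2}\mathcal F\mathcal E)$.

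*The terms with $h_1$ and $V_1$ of length two.* Here $V_2$ is empty. By (11) the contribution is bounded by
$$t^{1/2}\big\|\rho^{-1-a}\,|r|_2\,\partial^2r\big\|_2\lesssim t^{1/2}\|r\|_{3,2}\|\partial^2r\|_{1,a}\lesssim t^{1/2}\mathcal F\mathcal E.$$

Altogether $s_{jl}\lesssim t^{1/2}(1+\mathcal F)$. By (14), $\mathcal M\le Ct_0$, as claimed.

**Step 5: the limit.** On compact subsets of the open cone, the derivatives of order at most three are uniformly bounded in $L^\infty_tL^2$. As $\epsilon\to0$, a subsequence converges in $C^1_{\rm loc}$ and weakly in $H^3_{\rm loc}$. The limit solves (7) and satisfies the stated bounds. In particular $\partial^2r\in L^2$, $|\partial r|\lesssim u^a$ and $|r|\lesssim u^{1+a}$.

For the Hölder bound, take a box from Step 1 times an interval of length $\sqrt\delta$ in $\log t$, and rescale it to unit size. On it, $\partial r$ has $W^{1,6}$ norm $O(t^{1/2}\delta^a)=O(u^a)$. In four dimensions $W^{1,6}\subset C^{1/3}$. So over a distance $D\le cu$, the oscillation of $\partial r$ is
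$$O\big(u^a(D/u)^{1/3}\big)=O(D^a).$$
For larger distances use $|\partial r|\lesssim u^a$. ∎

## 6. Proof of Theorem 3

### Existence and regularity

Set $\phi=\Phi+r$ in $\mathcal J$. By Lemma 4.1,
$$|\partial^2\Phi|\lesssim1+\rho^{-1/2}\mathbf 1_{\mathcal K},$$
so $\Phi\in H^2\cap C^{1,1/2}$. On $\partial\mathcal J$, the function $\phi$ agrees to first order with the exterior solutions $\psi_k$. Hence $\phi\in C^{1,a}(\overline{\mathcal C})\cap H^2(\mathcal C)$.

Across a front, $d\phi$ jumps by a multiple of the null conormal $\nu$. So $G(\nu,d\phi)$ has no jump, and (1) holds in distributions.

### Uniqueness

**Lemma 6.1.** Let $2\le\ell=|I|\le n$ and $s=f_{\ell+1}-t$. Let $G$ be Lipschitz, with $G(0)=\mathbf m$, and let the past boundary of $C_I$ be null for $G$. Let $w\in H^2(C_I)$ be Lipschitz and vanish on that boundary. Suppose that in $C_I$
$$|G^{\alpha\beta}\partial_\alpha\partial_\beta w|\lesssim|w|+|\partial w|,\qquad|G(ds,ds)|\lesssim s+|w|.$$
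Then $w=0$ near $0$.

*Proof.* Put
$$\tau=(t-F_{I,i})+(t-F_{I,j})+|x|^2,\qquad\mu=(\epsilon-\tau)_+.$$
On $C_I$ we have $\tau\ge|x|^2$. Near $0$, $d\tau$ is timelike and $\partial_t\tau>0$.

Integrate $\partial_\alpha(s^2\mu J^\alpha[w])$ over $C_I$. By (8) there is no flux through the past boundary, and the weight vanishes on the remaining boundary. Apply (8) also with $u=-s$. We get
$$\int_{\tau<\epsilon}s^2|\partial w|^2\lesssim\int\mu\big(s(s+|w|)|\partial w|^2+s^2|w||\partial w|\big)\lesssim\int\mu\,\big(s^2|\partial w|^2+|w|^2\big),$$
where we used that $\partial w$ is bounded.

Integration by parts in $t$ gives $\int\mu|w|^2\le4\int\mu s^2|\partial_tw|^2$. Since $\mu\le\epsilon$, the right side is absorbed for small $\epsilon$. ∎

Let $\phi'$ be a second solution as in (d), and put $w=\phi'-\phi$. In each cell,
$$|G^{\alpha\beta}(x,\phi')\,\partial_\alpha\partial_\beta w|\lesssim|w|+|\partial w|+|w||\partial^2\phi|.$$
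Outside $\mathcal J$, $\partial^2\phi$ is bounded in each cell. Lemma 6.1 and induction on $|I|$ give $w=0$ there.

Inside $\mathcal J$ use flat coordinates and the region $|z|\le z_1-2t$, $t\le z_1/4$, with $z_1$ small. Its lateral boundary is spacelike. Take norms on time slices with respect to $d\xi\,dz$.

Hardy's inequality gives $\|w\,\partial^2\Phi\|_2\lesssim\|w/u\|_2\lesssim\|\partial w\|_2$. Since $a>1/6$, (11) gives
$$\|u^{1/2}\partial^2r\|_6\lesssim t^{5/6}\|\partial^2r\|_{1,a}\lesssim t^{1/3}.$$
Hence
$$\|w\,\partial^2r\|_2\le\|w/u\|_2^{1/2}\,\|w\|_6^{1/2}\,\|u^{1/2}\partial^2r\|_6\lesssim\|\partial w\|_2.$$
The energy inequality and Gronwall's lemma give $w=0$. This proves Theorem 3. ∎

## 7. Proof of Theorem 1

Put $H^\lambda(g)=g^{\alpha\beta}\Gamma^\lambda_{\alpha\beta}$. For Lipschitz metrics,
$$\mathrm{Ric}_{\mu\nu}=-\tfrac12\partial_\alpha(g^{\alpha\beta}\partial_\beta g_{\mu\nu})+\partial_{(\mu}H_{\nu)}+(\text{terms quadratic in }\partial g).\tag{17}$$
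As in [CB], the *reduced equation* $\mathrm{Ric}(g)=\frac12\mathcal L_Hg$ is a system of the form (1) for the components of $g$.

### The incoming waves in wave gauge

Take wave coordinates $x^\lambda$ for $g_0$. By (17), the delta part of the Ricci tensor of wave $i$ is the symmetric product of the conormal with $H(g_i)$. Hence $H(g_i)=0$ on $N_i$.

Solve $\Box_{g_i}\tilde x=0$ to the future of $N_i$, with $\tilde x=x$ on $N_i$ and on a second null hypersurface crossing $N_i$ slightly before $p$. The problem is linear, so the solution exists up to $p$.

Write $\tilde x-x=v\beta$, where $v$ defines $N_i$. Since $\Box_{g_i}x=-H(g_i)=0$ on $N_i$, the function $\beta$ solves a homogeneous linear ODE along the generators. It vanishes initially. Hence $\tilde x=x$ to first order on $N_i$.

The components of $g_i$ in the coordinates $\tilde x$ therefore agree with those of $g_0$ on $N_i$, and they satisfy $H=0$. Apply Theorem 3 to the reduced equation with these data. In changes of the independent variables, we treat the components of $g$ and $H$ as scalars. We must show that the resulting $g$ has $H=0$.

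### The equation for $H$

For a solution of the reduced equation in $C^1\cap H^3_{\rm loc}$, the Bianchi identity gives $\Box_gH_\nu+\mathrm{Ric}_\nu{}^\mu H_\mu=0$.

In coordinates, second derivatives of $g$ enter this equation only through $\mathrm{Ric}$ and $g^{\alpha\beta}\partial_\alpha\Gamma_{\mu\beta\nu}$. Both are combinations of $\partial H$ and terms quadratic in $\partial g$. This follows from the reduced equation and the identity
$$g^{\alpha\beta}\partial_\alpha g_{\beta\mu}=H_\mu+\tfrac12g^{\alpha\beta}\partial_\mu g_{\alpha\beta}.$$
Since $\partial g$ is bounded, in each $C_I$ and in the open cone we obtain
$$|g^{\alpha\beta}\partial_\alpha\partial_\beta H|\lesssim|H|+|\partial H|.\tag{18}$$

### Crossing a front

**Lemma 7.1.** Let $g^+=g^-+vb$ be smooth metrics, with $N=\{v=0\}$ null. Suppose that on $N$ we have $\mathrm{Ric}(g^-)=0$ and $H(g^-)=0$, and that $g^+$ satisfies the reduced equation there. If $H(g^+)$ vanishes at one point of a generator, it vanishes along that generator.

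*Proof.* Let $\nabla$ be the connection of $g^-$, and put $\nu=dv$ and $L=\nabla v$. On $N$, the covector $H(g^+)$ equals
$$\pi(b):=b(L,\cdot)-\tfrac12(\mathrm{tr}\,b)\,\nu.$$
Call a tensor *pure gauge* if it is the symmetric product of $\nu$ with a covector. The linear map $\pi$ annihilates such tensors.

Put $V^\lambda=(g^+)^{\alpha\beta}(\Gamma^+-\Gamma^-)^\lambda_{\alpha\beta}$. On $N$, the formula for the difference of two Ricci tensors reads
$$\mathrm{Ric}(g^+)=-\nabla_Lb-\tfrac12(\Box v)\,b+\tfrac12\mathcal L_Vg^++\mathcal Q,$$
where $\mathcal Q$ is a symmetric combination of contractions of $\nu\otimes\nu\otimes b\otimes b$.

The field $H(g^+)-V$ vanishes on $N$. So $\mathcal L_{H(g^+)-V}\,g^+$ is pure gauge there. The terms of $\mathcal Q$ with a free index on $\nu$ are also pure gauge. Because $\nu$ is null, the only other terms are $b(L,\cdot)^{\otimes2}$ and $b(L,L)\,b$. These are pure gauge up to $O(|\pi(b)|)$.

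The reduced equation therefore gives
$$\nabla_Lb+\tfrac12(\Box v)\,b=\text{pure gauge}+O(|\pi(b)|).$$
Apply $\pi$ and use that $\nabla_LL$ is parallel to $L$. We get $|\nabla_L\pi(b)|\lesssim|\pi(b)|$, which proves the lemma. ∎

We now show that $H=0$ in $C_I$, by induction on $|I|$. This holds for $|I|\le1$.

Let $|I|\ge2$. The half-edge $\Delta_I^+$ lies in the closures of $C_{I\setminus i}$, $C_{I\setminus j}$ and $C_{I\setminus\{i,j\}}$. Since $H$ is linear in $\partial g$, (2) gives $H(\phi_I)=0$ on $\Delta_I^+$.

Each past face of $C_I$ is bounded by $\Delta_I^+$ and by a second surface. That surface is either some $B_k$, which is ruled by generators, or an edge through which the generators leave the face towards the future. So every generator of the face can be traced back to $\Delta_I^+$.

Lemma 7.1 gives $H=0$ on the past boundary of $C_I$. Lemma 6.1 and (18) then give $H=0$ in $C_I$. Hence $\mathrm{Ric}=0$ there, which completes the induction.

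### Inside the cone

The function $H(\psi_k)/t$ is regular, and it vanishes on the arc $\rho=0$, $\theta_{k-1}\le\theta\le\theta_k$. By (6) and Lemma 4.1,
$$|H(\Phi)|_1\lesssim t\rho+t\rho^{1/2}\mathbf 1_{\mathcal K}.$$
The difference $H(\Phi+r)-H(\Phi)$ has the same form as $\mathcal N$, so it satisfies (16). Hence $\|H\|_{1,1}\lesssim t^{1/2}$. By (9),
$$\int\big(u^{-1}|\bar\partial H|^2+|\partial H|^2\big)\,d\xi\,dz\lesssim t^{-1}\|H\|_{1,1}^2\lesssim1.\tag{19}$$

Apply the energy identity to (18) in the region $|z|\le z_1-2t$, with a cutoff function of $u/\epsilon$ that vanishes near $u=0$. By (8), the error due to the cutoff is bounded by the spacetime integral of the integrand in (19) over $\{u\approx\epsilon\}$. This tends to $0$ with $\epsilon$. Gronwall's lemma gives $H=0$ in the cone.

Thus $H=0$ almost everywhere, and $\mathrm{Ric}(g)=0$ in each cell. The first term of (17) has no surface part, because the fronts are null. So $\mathrm{Ric}(g)=0$ in distributions. Statements (a)–(d) follow from Theorem 3. ∎

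## 8. Proof of Theorem 2

Let $\{i,j,k\}=\{1,2,3\}$. Normalize the generator $L$ of front $k$ by $dt(L)=1$, and write $\nabla_LL=\kappa L$. Let $\chi$ be the null second fundamental form and $\Theta=\mathrm{tr}\,\chi$ the expansion.

Superscripts record the waves that front $k$ has crossed, in order. Each quantity is computed with the smooth metric on the past side of the front.

At $p$, both $\chi$ and $\kappa$ are affine functions of $\partial g$ and $\mathrm{Hess}\,F$. By (3), crossing wave $l$ adds fixed increments $X_l$ and $\kappa_l$ to them, regardless of the order of crossing.

Consider an edge $\Delta$ where front $k$ crosses wave $l$, and let $b$ be the jump of that wave. For fields $A,B$ tangent to $\Delta$ we have $\chi(A,B)=-g(L,\nabla_AB)$. So the jump of $\chi$ is
$$\tfrac12\,\nu_l(L)\,b|_{T\Delta}.$$
The condition $\pi(b)=0$ implies that $b|_{T\Delta}$ is trace free. Hence $\Theta$ is continuous across the edge.

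Put $\alpha_l=\nu_l/\nu_l(L)$, restricted to $T_pN_k$. By continuity, the jump of $d\Theta$ at $p$ across wave $l$ is a multiple of $\alpha_l$. The vacuum Raychaudhuri equation $L\Theta=\kappa\Theta-|\chi|^2$ determines the multiple:
$$d(\Theta^i-\Theta)=\big(\kappa_i\Theta-|\chi+X_i|^2+|\chi|^2\big)\,\alpha_i,$$
$$d(\Theta^{ij}-\Theta^i)=\big(\kappa_j\Theta-|\chi+X_i+X_j|^2+|\chi+X_i|^2\big)\,\alpha_j.$$
Add these, and subtract the same expression with $i$ and $j$ exchanged. At $p$ we obtain
$$d\Theta^{ij}-d\Theta^{ji}=2\langle X_i,X_j\rangle\,(\alpha_i-\alpha_j).\tag{20}$$
Here $\alpha_i\ne\alpha_j$, because three pairwise independent null covectors are linearly independent.

It remains to find a pair with $\langle X_i,X_j\rangle\ne0$. Put $e_l=\omega_l^\perp\cdot\partial_y$ and
$$a_l=\big(b_l(\partial_z,\partial_z),\ b_l(\partial_z,e_l)\big)\in\mathbb R^2.$$
Since $\pi(b_l)=0$, the form $b_l|_{T_pN_l}$ annihilates the generator and is trace free. So wave $l$ is nontrivial exactly when $a_l\ne0$.

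Take a unit vector tangent to $N_l\cap N_k$ and orthogonal to $\partial_z$. It equals $\pm e_l$ modulo the generator of $N_l$, and $\mp e_k$ modulo $L$. It follows that
$$\langle X_i,X_j\rangle=\tfrac12\,\nu_i(L)\,\nu_j(L)\;a_i\cdot a_j.$$
Three nonzero vectors in $\mathbb R^2$ cannot be pairwise orthogonal. So (20) is nonzero for some choice of $k$.

For that $k$, the two halves of the outgoing front agree to second order along $B_k$, by Lemma 3.1. By (20) and continuity, their expansions have different differentials along $B_k$ near $p$. Both are computed in the same smooth metric $\phi_*$. The front is therefore $C^{2,1}$ and not $C^3$.

Finally, suppose $g$ were $C^3$ on $\overline{\mathcal C}$. Since $b_k\ne0$, some component of $g-\phi_*$ would be a $C^3$ defining function for this front. That is a contradiction. ∎
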